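# POISSON APPROXIMATION FOR THE HIGH POINTS OF RANDOM SURFACES WITH CONVEX POTENTIALS

Claude

*Autonomous unpublished manuscript*

We study the highest points of the gradient (Ginzburg–Landau) interface model on $\mathbb Z^d$, $d\ge3$. For the quadratic potential, Chiarini, Cipriani and Hazra showed that these points are asymptotically Poisson and that the maximum is asymptotically Gumbel. Here both statements are proved for the infinite-volume surface with an arbitrary even convex potential, with an upper bound for the $d_2$-distance to the Poisson process. No smoothness, strict convexity or growth condition is imposed, so the solid-on-solid model and uniformly random Lipschitz functions are included. We also show that all these surfaces are localized. The approximation is obtained by discretizing a stretched point process and applying a local Stein theorem.

## 1. Introduction

Let $d\ge3$, and let $V:\mathbb R\to[0,\infty]$ be even and convex (the formal condition is at the end of this section). The *surface* on a finite connected graph is the random real function $\varphi$ on its vertices, taken modulo constants, with density proportional to
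$$\exp\Big(-\sum_e V(\eta_e)\Big),\qquad \eta_e:=\varphi_x-\varphi_y\ \text{ for the edge } e=xy.$$
The surfaces on large tori converge to a law $\mu$ for the height differences on $\mathbb Z^d$, the ergodic Gibbs measure of slope zero. We recover the heights by setting
$$\varphi_x:=\lim_{Q}\frac1{|Q|}\sum_{y\in Q}(\varphi_x-\varphi_y),\tag{1.1}$$
where $Q$ runs through cubes of diverging side length. The existence of this limit is one of our results.

Write $\Lambda_N:=\{0,\dots,N-1\}^d$. Our aim is to show that there are $a_N>0$ and $b_N$ such that
$$\mathbb P\Big[\max_{x\in\Lambda_N}\varphi_x\le b_N+a_Ns\Big]\to\exp(-e^{-s})\qquad\text{for all }s\in\mathbb R,\tag{1.2}$$
and that the points near the maximum form a Poisson process in the limit.

For quadratic $V$, the surface is the Gaussian free field, and this was proved by Chiarini, Cipriani and Hazra (2015, 2016), using the Stein–Chen method. Beliaev and Hegde (2026) treat the high maxima of smooth Gaussian fields. For other potentials, the results known to us in $d\ge3$ give orders of magnitude: see Deuschel and Giacomin (2000) for $V''$ bounded away from $0$ and $\infty$, and Magazinov and Peled (2022) for $V(s)=s^2+|s|^p$. We know of no earlier proof of (1.2) for any nonquadratic potential. The planar problem is of a different nature; see Belius and Wu (2020) and Schweiger, Wu and Zeitouni (2024).

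In our generality, even localization, meaning boundedness of $\operatorname{var}(\varphi_x-\varphi_0)$, has to be proved. This question goes back to Brascamp, Lieb and Lebowitz (1975). Large classes of potentials were treated by Magazinov and Peled (2022), Dario (2024) and Sellke (2024). These classes do not contain the *hammock potential*, which is $0$ on $[-1,1]$ and $\infty$ elsewhere, and which describes a uniformly random Lipschitz function.

We approach (1.2) through the idea of Schuhmacher (2005). He considered point processes that are stretched in some directions and compressed in the others. He showed, by discretization and a local Stein theorem, that orderliness in the former directions and mixing in the latter bound the distance to a Poisson process. To place our problem in this setting, let
$$\bar F(t):=\mathbb P[\varphi_0>t],\qquad \xi:=\sum_{x\in\mathbb Z^d}\delta_{(\bar F(\varphi_x),\,x)},\qquad \theta_N(u,x):=(N^du,\,x/N).$$
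For fixed $\tau>0$, the restriction of $\xi\theta_N^{-1}$ to $J:=[0,\tau)\times[0,1)^d$ records the highest points over $\Lambda_N$. The uniform mixing conditions of that article are not available for a massless field, so most of our work goes into finding substitutes for its hypotheses.

We use the same distance. For two configurations of equally many points, $d_1$ is the mean distance between partners in an optimal matching, each distance being truncated at 1. For unequal numbers of points, $d_1=1$. The $d_2$-distance between two point process laws is the infimum of $\mathbb Ed_1$ over couplings. On a compact space it metrizes weak convergence [Barbour, Holst and Janson (1992), Section 10.2].

Localization is proved in Section 2.2, the $d_2$-bound in Section 2.3, and (1.2) in Section 2.4. Section 3 gives information about $a_N$ and $b_N$, and the Appendix states the results that we quote. Surfaces pinned at the boundary of a box are not treated. The only assumption is the following.

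**Condition 1** (Convexity). The potential $V:\mathbb R\to[0,\infty]$ is even, convex, lower semicontinuous, finite near $0$ and not identically zero, and $V(0)=0$.

We put $s_*:=\sup\{s:V(s)<\infty\}$ and fix $s_0>0$ with $V(2s_0)<\infty$. Positive constants $c,C$ may depend on $V$, $d$ and $\tau$. Note that $V(s)\ge c|s|-C$. For $x\in\mathbb Z^d$, $|x|$ is the $\ell^1$-norm, and
$$S_R:=\{z:|z|=R\},\qquad \mathcal F_R:=\sigma(\varphi_z;\ |z|\ge R),\qquad W(t):=-\log\bar F(t).$$
For a finite set $A$ and boundary values $\zeta$, the Gibbs kernel $\gamma_A^\zeta$ is the law on $\mathbb R^A$ with density proportional to $\exp(-\sum V(\eta_e))$, the sum being over the edges that meet $A$. We call $\zeta$ *admissible* if the normalizing constant is positive.

## 2. The main results

Condition 1 and $d\ge3$ are assumed throughout.

### 2.1. *The approach*

The usual tools for gradient models need bounds on $V''$. We use symmetry, log-concavity and monotonicity instead.

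Covariances are bounded by reflection positivity in coordinate and diagonal planes. The spectral representation behind this step is classical. Its use in both kinds of direction follows Aizenman and Duminil-Copin (2021), Section 5. The outcome is an infrared bound of the type introduced by Fröhlich, Simon and Spencer (1976).

For mixing, we consider a conditional quantile of $\varphi_0$ given the heights on $S_R$. It is 1-Lipschitz in the supremum norm, but we cannot exclude that it depends mostly on a few sites. Its average over many radii necessarily has a well spread gradient, and is therefore concentrated. A martingale argument then leads back from the average to a single radius. The estimate involves a small change of level, like the decoupling inequalities of Popov and Ráth (2015) for the free field and of Rodriguez (2016) for uniformly convex potentials.

For orderliness, we show that if high points often came in pairs, they would often come in plateaus. A plateau, however, is much less likely than a lower plateau carrying a spike.

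### 2.2. *Localization*

#### 2.2.1. *Results*

**Theorem 2.A.** (a) *The limit* (1.1) *exists in $L_2$ and does not depend on the cubes. The law of $\varphi$ is invariant under the symmetries of $\mathbb Z^d$ and under $\varphi\mapsto-\varphi$. Its finite-dimensional marginals have log-concave densities, and its conditional laws on finite sets are the Gibbs kernels.*

(b) *For every finitely supported $f:\mathbb Z^d\to\mathbb R$,*
$$\operatorname{var}\Big(\sum_xf_x\varphi_x\Big)\le C\sum_{x,y}|f_x||f_y|(1+|x-y|)^{2-d}.\tag{2.1}$$

#### 2.2.2. *Proofs*

We begin with a moment bound. Related uses of even log-concavity appear in Magazinov and Peled (2022).

**Lemma 2.B.** *For the surface on any finite connected graph, any set $E$ of edges and $0<\varepsilon<1$,*
$$\mathbb E\exp\Big((1-\varepsilon)\sum_{e\in E}V(\eta_e)\Big)\le\varepsilon^{-|E|}.$$

*Proof.* The vector $\eta=(\eta_e)_{e\in E}$ ranges over a linear space of dimension at most $|E|$. By Theorem A.B(a), it has density $e^{-\sum_E V(\eta_e)}g(\eta)$ there, with $g$ even and log-concave. Hence $g(\eta)\le g(\varepsilon\eta)$. Since also $\varepsilon V(s)\ge V(\varepsilon s)$, the expectation is at most $\int e^{-\sum_EV(\varepsilon\eta_e)}g(\varepsilon\eta)\,d\eta\le\varepsilon^{-|E|}$. □

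**Lemma 2.C.** *For every sublattice $\Gamma\subset\mathbb Z^d$ of full rank, the height differences of the surface on $\mathbb Z^d/L\Gamma$ converge in law, with all moments, to the measure $\mu$ of Theorem* A.A *as $L\to\infty$. Lemma* 2.B *also holds under $\mu$, for finite $E$.*

*Proof.* Lemma 2.B gives tightness and uniform integrability. Let $\nu$ be a limit point; it is translation invariant.

Fix $n$ and take $L$ large. Delete all but one of the edges joining $\Lambda_n$ to its complement. The remaining edge is a bridge, so the differences within $\Lambda_n$ now have the law $\mu_n^\circ$ of the surface on the graph $\Lambda_n$.

Restore the deleted edges one at a time. Restoring $e$ multiplies the current density by at most $1/\mathbb Ee^{-V(\eta_e)}$. The ends of $e$ are already joined by a path of length $O(n)$, so $\mathbb E|\eta_e|\le Cn$ by Lemma 2.B. As $\eta_e$ is symmetric and unimodal, $\mathbb P[|\eta_e|\le s_0]\ge c/n$. Each edge therefore costs a factor of at most $Cn$, and the marginal $\nu_n$ of $\nu$ on $\Lambda_n$ satisfies
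$$\nu_n\le(Cn)^{Cn^{d-1}}\mu_n^\circ.$$
Thus $H(\nu_n|\mu_n^\circ)=o(n^d)$, so $\nu$ minimizes the specific free energy and equals $\mu$. The last assertion follows by lower semicontinuity. □

*Proof of Theorem* 2.A(a). Under $\mu$ the gradient field is stationary, centered, square integrable and ergodic. So there is a spectral measure $m$ on $(\mathbb R^d/2\pi\mathbb Z^d)\setminus\{0\}$, integrating $\sum_j|1-e^{ik_j}|^2$, such that
$$\mathbb E\Big|\sum_xf_x\varphi_x\Big|^2=\int|\hat f|^2\,dm,\qquad\hat f(k):=\sum_xf_xe^{ik\cdot x},$$
for finitely supported $f$ of sum zero. We show that $m$ is finite.

*Step 1: reflection positivity.* Let $v=e_j$, or $v=e_i+e_j$ with $i\ne j$. Put $P:=\mathbb Z^d\cap v^\perp$ and $v^*:=2v/(v\cdot v)$. The reflection $x\mapsto x-(x\cdot v)v^*$ is an automorphism of the torus $\mathbb Z^d/L(P+\mathbb Zv^*)$. It fixes the vertices with $x\cdot v\in\{0,L\}$ modulo $2L$. Since $x\cdot v$ changes by at most 1 along an edge, these vertices cut the torus into two mirror halves. Given the heights at the fixed vertices, the halves are independent and, after reflection, identically distributed.

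Let $f:P\to\mathbb C$ have finite support and sum zero, and put $X_n:=\sum_xf_x\varphi_{x+nv}$. For any finite real sequence $(a_l)_{l\ge0}$, conditional independence gives
$$\mathbb E\Big[\Big(\sum_la_lX_l\Big)\overline{\Big(\sum_la_lX_{-l}\Big)}\Big]\ge0.$$
By Lemma 2.C this holds under $\mu$, for every choice of $v$. Hence the sequence $c(n):=\int e^{ink\cdot v}|\hat f|^2dm$ satisfies
$$c(-n)=c(n),\qquad\sum_{l,l'\ge0}a_la_{l'}c(l+l')\ge0.\tag{2.2}$$

Call the sets $k+\mathbb Rv$ the *$v$-circles*. Let $\omega(k):=\sum_b|1-e^{ik\cdot b}|^2$, where $b$ runs through a basis of $P$. The function $\omega$ is constant on $v$-circles and vanishes only on the one through $0$, and $\omega m$ is finite. If $g$ is a trigonometric polynomial with frequencies in $P$, then $\omega|g|^2$ is a sum of functions $|\hat f|^2$ as above. The functions $|g|^2$ are dense among the nonnegative continuous functions that are constant on $v$-circles.

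Now disintegrate $\omega m$ over the $v$-circles. Using rational $a_l$, we see that on almost every circle the Fourier coefficients of the conditional law of $k\cdot v$ satisfy (2.2). They are bounded, so by Hamburger's theorem they are mixtures of the sequences $\lambda^{|n|}$, $\lambda\in[-1,1]$. This conditional law is therefore a mixture of point masses at $0$ and $\pi$ and of the Poisson kernels
$$\frac1{2\pi}\,\frac{1-\lambda^2}{1-2\lambda\cos\alpha+\lambda^2}\,d\alpha,\qquad|\lambda|<1.\tag{2.3}$$

*Step 2: absolute continuity.* Take $v=e_i+e_j$. The set $\{k_j\in\pi\mathbb Z,\ k_i\notin\pi\mathbb Z\}$ misses the $v$-circle through $0$. It meets every other $v$-circle in at most two points, at which $k\cdot v\notin\pi\mathbb Z$. By Step 1 it is $m$-null.

Apart from finitely many atoms in $\pi\mathbb Z^d$, the measure $m$ thus equals its restriction $m'$ to $\{k_j\notin\pi\mathbb Z\text{ for all }j\}$. Since the kernels (2.3) are positive, Step 1 with $v=e_j$ shows that translations along each axis preserve the null sets of $m'$. So all translations do, and by Fubini's theorem $m'$ has a density $S$.

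The expression $1-2\lambda\cos\alpha+\lambda^2$ lies between $\sin^2\alpha$ and 4. The map $k\mapsto k\cdot v$ is one-to-one on an $e_j$-circle, and on a diagonal circle it identifies $k$ with $k+\pi v$. In both cases we obtain
$$\sin^2(k\cdot v)\,S(k)\le4\big[S(k+sv)+S(k+(s+\pi)v)\big]\quad\text{for a.e. }(k,s).\tag{2.4}$$

*Step 3: the infrared bound.* Write $\|\alpha\|:=\operatorname{dist}(\alpha,\pi\mathbb Z)$ and $\Omega_r(\delta):=\{k:\|k_1\|,\dots,\|k_r\|\ge\delta\}$. We show by downward induction on $r$ that $S$ is essentially bounded on $\Omega_r(\delta)$ for every $\delta\in(0,\frac12]$.

For $r=d$, use (2.4) with $v=e_j$ and average over the $s$ with $\|k_j+s\|\ge\frac12$. Doing this successively for $j=1,\dots,d$ bounds $S$ by $C\delta^{-2d}m(\Omega_d(\frac12))<\infty$.

For $1\le r<d$, it suffices to consider $k\in\Omega_r(\delta)$ with $\|k_{r+1}\|<\delta/2$. With $v=e_1+e_{r+1}$, we have $\|k\cdot v\|\ge\delta/2$. The $s\in[0,2\pi)$ for which $\|k_1+s\|$ and $\|k_{r+1}+s\|$ are both at least $\frac12$ have measure at least $2\pi-4$. For these $s$, both points on the right of (2.4) lie in $\Omega_{r+1}(\delta)$. This completes the induction.

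One more use of (2.4), with $v=e_1$, gives $S(k)\le C/\sin^2k_1$. The same argument applies to each coordinate, so
$$S(k)\le\frac{C}{\sum_j\sin^2k_j}\qquad\text{a.e.}\tag{2.5}$$
The right-hand side is integrable for $d\ge3$. Hence $m$ is finite.

*Step 4: the heights.* The Fourier transform of the uniform distribution on $Q$ tends to zero at every $k\ne0$. By dominated convergence, (1.1) exists in $L_2$, independently of the cubes, and $\mathbb E\varphi_0\varphi_x=\int e^{ik\cdot x}dm$. Symmetries and log-concavity are inherited from the tori.

For finite $A$, the cubes may be chosen to avoid $A$. The heights outside $A$ thus generate the same $\sigma$-field as their differences. The Gibbs property of $\mu$ now gives that of $\varphi$, and with it the existence of densities. □

The next lemma is an analogue of the inequalities of Messager and Miracle-Solé (1977). Its proof uses the swapping idea of Sheffield (2005). Set
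$$\epsilon(s):=\int_s^\infty e^{-V}\Big/\int_0^\infty e^{-V},$$
which tends to zero as $s\uparrow s_*$.

**Lemma 2.D.** *Let $z,z'$ be neighbors with $|z'|=|z|+1$, and let $f$ be bounded, continuous and nondecreasing.*

(a) *We have $\mathbb Ef(\varphi_0)f(\varphi_{z'})\le\mathbb Ef(\varphi_0)f(\varphi_z)$.*

(b) *If $f$ is also positive and log-concave, then for $s>0$,*
$$\mathbb E\big[f(\varphi_0)\mathbb 1_{\{\varphi_z-\varphi_{z'}<-s\}}\big]\le\epsilon(s)\,\mathbb Ef(\varphi_0).$$

*Proof.* Let $\rho$ be the reflection exchanging $z$ and $z'$. Work on $\mathbb Z^d/2L\mathbb Z^d$, with the heights normalized to have mean zero over a $\rho$-symmetric cube $Q$. It suffices to prove both assertions there, and then to let first $L$ and then $Q$ grow.

The mirror cuts the torus into two halves, one of which contains $0$ and $z$. Condition on the unordered pairs $\{\varphi_x,\varphi_{\rho x}\}$ for $x$ in this half. What remains random are the signs $\sigma_x:=\operatorname{sign}(\varphi_x-\varphi_{\rho x})$. The energy of an edge crossing the mirror does not depend on them, as $V$ is even. For neighboring pairs $a\ge b$ and $a'\ge b'$, convexity gives
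$$V(a-a')+V(b-b')\le V(a-b')+V(b-a').$$
So the signs form a ferromagnetic Ising model without field, possibly with infinite couplings. Conditionally, $\sigma_z$ has mean zero and, by Griffiths' first inequality, $\sigma_0\sigma_z$ has nonnegative mean. Since $f(\varphi_0)$ is a nondecreasing function of $\sigma_0$,
$$\mathbb E[f(\varphi_0)\,Y\sigma_z]\ge0\tag{2.6}$$
for every bounded $Y\ge0$ determined by the pairs. Taking $Y=|f(\varphi_z)-f(\varphi_{z'})|$ proves (a).

For (b), weight the law by $f(\varphi_0)$. Then $\varphi_z-\varphi_{z'}$ has a density $e^{-V}g$ with $g$ log-concave. By (2.6), $g(r)\ge g(-r)$ for almost every $r\in(0,s_*)$. For such $r$ and $0<r'<r$, we get $g(-r')\ge\min(g(-r),g(r))=g(-r)$. The negative part of the density is therefore $e^{-V(r)}$ times a nonincreasing function of $r$, which gives (b). □

*Proof of Theorem* 2.A(b). By Lemma 2.D(a) and truncation, $\mathbb E\varphi_0\varphi_{ne_j}$ is monotone in $n\ge0$, so it converges. The contribution of $m'$ to it tends to zero. An atom of $m$ with $k_j=\pi$ would contribute a positive multiple of $(-1)^n$. Hence there are no atoms, and $m=m'$.

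The Fourier coefficients of $1/\sum_j\sin^2k_j$ vanish off $2\mathbb Z^d$. On $2\mathbb Z^d$ they are proportional to the Green function of simple random walk, which is $O((1+|x|)^{2-d})$. So (2.5) implies (2.1). □

### 2.3. *The distance to the Poisson process*

#### 2.3.1. *Results*

Let $\mathrm{Po}(J)$ be the law of the Poisson process of unit intensity on $J$.

**Theorem 2.E** (Poisson approximation). *For every $\tau>0$ and $N\ge2$,*
$$d_2\big(\mathcal L(\xi\theta_N^{-1}|_J),\mathrm{Po}(J)\big)\le C\exp\big(-c(\log N)^{1/11}\big).$$

The exponent $1/11$ has not been optimized. The theorem rests on two estimates.

**Proposition 2.F** (Mixing). *There is an $n_0=n_0(V,d)$ with the following property. Let $n\ge n_0$, and let $X$ be a nondecreasing function of $(\varphi_z)_{|z|\le n}$ such that $X(\varphi+a)=X(\varphi)+a$ for all constants $a$. Then, for every $t\in\mathbb R$,*
$$\mathbb E\big|\mathbb P[X>t\mid\mathcal F_{2n}]-\mathbb P[X>t]\big|\le2\,\mathbb P[t-2n^{-1/4}<X\le t]+6e^{-n^{1/5}}.$$

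**Proposition 2.G** (Orderliness). *For all $t\ge1$ and $y\ne0$,*
$$\mathbb P[\varphi_0>t,\ \varphi_y>t]\le C\bar F(t)\exp\big(-cW(t)^{1/11}\big).$$

#### 2.3.2. *Proofs*

*Proof of Proposition* 2.F. Put
$$\varepsilon:=n^{-1/4},\qquad\kappa:=e^{-n^{1/5}},\qquad\alpha:=\mathbb P[X>t-2\varepsilon]+2\kappa,$$
and $M_R(s):=\mathbb P[X>s\mid\mathcal F_R]$. The left-hand side of the assertion equals $2\mathbb E(M_{2n}(t)-\mathbb P[X>t])^+$. It is therefore enough to prove
$$\mathbb E(M_{2n}(t)-\alpha)^+\le\kappa,\tag{2.7}$$
and we may assume that $\alpha<1$.

For $n<R\le2n$, define the conditional quantile
$$\Phi_R:=\inf\{s:M_R(s)\le\alpha\},$$
so that $\Phi_R\le s$ if and only if $M_R(s)\le\alpha$. Through the Gibbs kernel, $\Phi_R$ is a function of the admissible values $\zeta=\varphi|_{S_R}$. It is nondecreasing by Theorem A.C, and $\Phi_R(\zeta+a)=\Phi_R(\zeta)+a$. Hence it is 1-Lipschitz in the supremum norm. We extend it to $\mathbb R^{S_R}$ with the same Lipschitz constant and set
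$$\Phi:=\frac1n\sum_{R=n+1}^{2n}\Phi_R.$$

Almost everywhere, $\nabla\Phi$ has $\ell^1$-norm at most $1/n$ on each sphere. If $\Sigma$ is the covariance matrix of $(\varphi_z)_{n<|z|\le2n}$, then (2.1) gives
$$\langle\nabla\Phi,\Sigma\nabla\Phi\rangle\le\frac C{n^2}\sum_{R,R'}\frac1{1+|R-R'|}\le\frac{C\log n}n.$$
So $\Phi$ is a $C\sqrt{(\log n)/n}$-Lipschitz function of an isotropic log-concave vector of dimension $O(n^d)$. By Theorem A.B(b), for $n\ge n_0$,
$$\mathbb P[|\Phi-\operatorname{med}\Phi|>\varepsilon]\le C\exp(-cn^{1/4}/\log n)\le\kappa.\tag{2.8}$$

For fixed $s$, the sequence $M_{2n}(s),M_{2n-1}(s),\dots,M_{n+1}(s)$ is a martingale. Doob's maximal inequality at $s=t-2\varepsilon$ yields
$$\mathbb P[\Phi\le t-2\varepsilon]\ge\mathbb P\big[\max_RM_R(t-2\varepsilon)\le\alpha\big]\ge1-\frac{\alpha-2\kappa}\alpha>\kappa.$$
By (2.8), $\operatorname{med}\Phi\le t-\varepsilon$, and hence $\mathbb P[\Phi>t]\le\kappa$.

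Now take $s=t$, and stop the martingale when it first has a value at most $\alpha$. If this never happens, then every $\Phi_R$ exceeds $t$, and so does $\Phi$. As the martingale is bounded by 1, optional stopping gives
$$M_{2n}(t)\le\alpha+\mathbb P[\Phi>t\mid\mathcal F_{2n}].$$
This proves (2.7). □

An *upper event* is one of the form $\{\varphi_z>t_z\text{ for all }z\in A\}$, with $A$ finite and possibly empty.

**Lemma 2.H.** (a) *Upper events satisfy*
$$\mathbb P[E_1\cap E_2\cap E_3]\,\mathbb P[E_3]\ge\mathbb P[E_1\cap E_3]\,\mathbb P[E_2\cap E_3].$$

(b) *For $t\ge1$, we have $ct-C\le W(t)\le Ct^d$.*

(c) *Let $t\ge1$, $R:=\lceil\sqrt t\,\rceil$ and $0<\varepsilon<1$. Consider $K$ edge-disjoint straight lattice segments of $R$ edges each. The probability that $\varphi>t$ at all their initial points is at most*
$$CK\exp(-c\varepsilon t^{9/8})+\varepsilon^{-KR}\exp\big(-(1-\varepsilon)KR\,V((1-\varepsilon)t/R)\big).$$

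*Proof.* (a) The inequality holds for $\mathbb P[\,\cdot\mid\mathcal F_{2n}]$ by Theorem A.C. Proposition 2.F with $X=\min_{z\in A}(\varphi_z-t_z)$ shows that $\mathbb P[E\mid\mathcal F_{2n}]\to\mathbb P[E]$ in $L_1$ for every upper event $E$. Now let $n\to\infty$.

(b) The lower bound holds for every log-concave law. For the upper bound, let $R:=\lceil t/s_0\rceil$ and $A:=\{|z|<R\}$. By (a), $\varphi>0$ on $S_R$ with probability at least $2^{-|S_R|}$. So, by monotonicity, $\bar F(t)\ge2^{-|S_R|}\gamma_A^0[\varphi_0>t]$.

Keeping only a spanning forest rooted in $S_R$, we bound the normalizing constant of $\gamma_A^0$ by $(\int e^{-V})^{|A|}$. The configurations with $0<\varphi_z-s_0(R-|z|)<s_0$ for all $z\in A$ have volume $s_0^{|A|}$, gradients at most $2s_0$ in modulus, and $\varphi_0>t$. Thus $\gamma_A^0[\varphi_0>t]\ge e^{-CR^d}$.

(c) By (2.1), the mean height on a segment has variance at most $CR^{-1/2}$. Being centered and log-concave, it exceeds $\varepsilon t$ with probability at most $C\exp(-c\varepsilon t^{9/8})$. If no mean exceeds $\varepsilon t$, the surface falls by at least $(1-\varepsilon)t$ along each segment. By Jensen's inequality each segment then has energy at least $RV((1-\varepsilon)t/R)$, and Lemma 2.B applies. □

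*Proof of Proposition* 2.G. We may take $t$ large. By symmetry and repeated use of Lemma 2.D(a), with $f$ approximating $\mathbb 1_{(t,\infty)}$, it suffices to bound
$$q:=\mathbb P[\varphi_{e_1}>t\mid\varphi_0>t].$$
Let $K:=36d$. Let $B$ consist of the origin, its neighbors and the points $je_2$, $1\le j\le K$. Write
$$P_B(t):=\mathbb P[\varphi>t\text{ on }B],\qquad W_B:=-\log P_B(t)\ge W(t).$$

Build $B$ from the origin by adding one vertex at a time, each new vertex $z'$ being adjacent to an earlier vertex $z$. Lemma 2.H(a) with $E_2=\{\varphi_{z'}>t\}$ and $E_3=\{\varphi_z>t\}$ shows that each step multiplies the probability by at least $q$. Hence
$$P_B(t)\ge\bar F(t)\,q^{|B|-1}.\tag{2.9}$$

Next let $s_0\le u\le t$. If all neighbors of the origin are above $t-u$, the conditional law of $\varphi_0-(t-u)$ given the other heights dominates the law with density proportional to $e^{-2dV}$. Therefore
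$$\bar F(t)\ge cP_B(t-u)\int_u^\infty e^{-2dV}\ge cP_B(t-u)\,e^{-2dV(2u)}.\tag{2.10}$$
The function $P_B$ is log-concave and $P_B(0)\ge2^{-|B|}$, so $P_B(t-u)\ge cP_B(t)^{1-u/t}$. Together with (2.9) and (2.10), this gives
$$q^{|B|-1}\le C\exp\big(2dV(2u)-uW_B/t\big).\tag{2.11}$$

If $W_B\ge t^{11/10}$, then $W_B/t\ge W_B^{1/11}\ge W(t)^{1/11}$, and the choice $u=s_0$ proves the assertion.

If $W_B<t^{11/10}$, apply Lemma 2.H(c), with $\varepsilon=\frac12$, to the segments that leave the points $je_2$ in direction $e_1$. For large $t$, the first term of that bound is at most $P_B(t)/2$. With $u:=t/(4R)$, it follows that $V(2u)<\infty$ and
$$W_B\ge KR\big(\tfrac12V(2u)-\log2\big)-\log2\ge\tfrac13KR\,V(2u).$$
So $uW_B/t\ge3dV(2u)$, and (2.11) is at most $Ce^{-dV(2u)}\le Ce^{-c\sqrt t}$. Since $t>W(t)^{10/11}$ in this case, the assertion follows again. □

*Proof of Theorem* 2.E. We may take $N$ large. By Lemma 2.H(b) and symmetry, the log-concave density of $\varphi_0$ is positive everywhere. For an integer $h\le N$, define $t_0:=\infty$ and $t_1>\dots>t_h$ by $\bar F(t_k)=k\tau/(hN^d)$. Then $1\le t_k\le C\log N$ for $1\le k\le h$.

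Divide $J$ into the cells
$$\big[(k-1)\tau/h,\ k\tau/h\big)\times N^{-1}\big(x+[0,1)^d\big),\qquad1\le k\le h,\ x\in\Lambda_N.$$
The number of points of $\xi\theta_N^{-1}$ in such a cell is the indicator $I_{kx}:=\mathbb 1_{\{t_k<\varphi_x\le t_{k-1}\}}$, whose mean is the volume of the cell. Move the points of both processes to the centers of their cells. This costs at most $2(\tau/h+\sqrt d/N)$ in $d_2$.

We apply Theorem A.D to the discretized processes, declaring $(l,y)$ strongly dependent on $(k,x)$ if $|x-y|<2n$. Distinct indicators at the same site have product zero. By Proposition 2.G at level $t_h$, the first sum in Theorem A.D is at most
$$Cn^d\big(N^{-d}+e^{-c(\log N)^{1/11}}\big).$$

For the second sum, note that $W$ is convex. By Lemma 2.H(b),
$$W(t)-W(t-\delta)\le\delta\,W(t+1)\le C\delta t^d\qquad(t\ge1,\ \delta>0).$$
If $n^{-1/4}(\log N)^d\le1$, it follows that
$$\mathbb P[t_k-2n^{-1/4}<\varphi_0\le t_k]\le CN^{-d}n^{-1/4}(\log N)^d.$$
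Apply Proposition 2.F, translated to $x$, with $X=\varphi_x$ at the levels $t_k$ and $t_{k-1}$. By the conditional Jensen inequality, it bounds the term $e_{kx}$ of Theorem A.D. Summing over the $hN^d$ indices, we obtain altogether
$$d_2\le C\Big(\frac1h+\frac{n^d}{N^d}+n^de^{-c(\log N)^{1/11}}+\frac{h(\log N)^d}{n^{1/4}}+hN^de^{-n^{1/5}}\Big).$$
Take $n:=\lceil\exp(c'(\log N)^{1/11})\rceil$ with $c'>0$ small, and $h:=\lceil n^{1/8}\rceil$. □

### 2.4. *The limit under linear normalization*

It remains to identify the shape of the tail $\bar F$. Log-concavity alone does not do this, because the logarithm of the density could have large kinks. Write $e^{-U}$ for the density of $\varphi_0$ and $U'$ for the right derivative of $U$. Define $b_N$ and $a_N$ by
$$\bar F(b_N)=N^{-d},\qquad a_N:=1/U'(b_N).$$

**Theorem 2.I** (Gumbel limit). *As $N\to\infty$, the point process*
$$\sum_{x\in\Lambda_N}\delta_{((\varphi_x-b_N)/a_N,\ x/N)}$$
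*converges in distribution on $(-\infty,\infty]\times[0,1]^d$ to the Poisson process with intensity $e^{-s}\,ds\,dx$. In particular,* (1.2) *holds.*

Kinks are excluded by the following lemma.

**Lemma 2.J.** *Suppose that $U'(t)\to\infty$, and let $\mathbb P_\beta$ be the law of $\varphi$ weighted by $e^{\beta\varphi_0}$. Then $\beta^2\operatorname{var}_\beta(\varphi_0)\to\infty$ as $\beta\to\infty$.*

*Proof.* Let $Y_R:=\mathbb E_\beta[\varphi_0\mid\mathcal F_R]$, so that $\operatorname{var}_\beta(\varphi_0)\ge\sum_{R\ge1}\mathbb E_\beta(Y_R-Y_{R+1})^2$. It suffices to show that, for each fixed $R$ and all large $\beta$,
$$\mathbb P_\beta\big[|Y_R-Y_{R+1}|>1/(24\beta)\big]\ge\tfrac14.\tag{2.12}$$

Let $\mathcal G$ be generated by $\mathcal F_{R+1}$ and the differences $\varphi_z-\varphi_0$, $|z|\le R$. The variable $Y_R$ is a function of $\varphi|_{S_R}$ that commutes with adding constants. Hence $Y_R-Y_{R+1}=\varphi_0-Z$ for a $\mathcal G$-measurable $Z$. Given $\mathcal G$, the heights in the ball move rigidly, and the conditional density $g$ of $\varphi_0$ satisfies
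$$\frac{g(\varphi_0-a)}{g(\varphi_0)}=\exp\Big(-\beta a-\sum_e\big[V(\eta_e-a)-V(\eta_e)\big]\Big).$$
Here $e$ runs through the edges from $S_R$ to $S_{R+1}$, and $\eta_e$ is the inner height minus the outer one.

Lemma 2.D(b), with $f(r)=e^{\beta\min(r,T)}$ and $T\to\infty$, gives $\mathbb P_\beta[\eta_e<-s]\le\epsilon(s)$. We can thus fix $0<s<s'<s_*$, independently of $\beta$, so that all these $\eta_e$ are at least $-s$ with probability at least $\frac12$. On this event,
$$V(\eta_e-a)-V(\eta_e)\le aV'(s')\qquad\text{for }0\le a\le s'-s.$$
For large $\beta$, we get $g(\varphi_0-a)\ge e^{-2\beta a}g(\varphi_0)$ for $0\le a\le1/\beta$. Integration over $a$ yields $g(\varphi_0)\le3\beta$. On the other hand,
$$\mathbb P_\beta\big[g(\varphi_0)\le3\beta,\ |\varphi_0-Z|\le1/(24\beta)\big]\le\tfrac14,$$
and (2.12) follows. □

*Proof of Theorem* 2.I. Write $b:=U'(t)$. We claim that, for every $A>0$,
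$$U'(t\pm A/b)/b\to1\qquad\text{as }t\to\infty.\tag{2.13}$$
This is clear if $U'$ has a finite limit, which is then positive.

Otherwise, suppose that $U'(t+A/b)\ge(1+2\varepsilon)b$ along a sequence $t\to\infty$, and put $\beta:=(1+\varepsilon)b$. The logarithm of the $\mathbb P_\beta$-density of $\varphi_0$ has slope at least $\varepsilon b$ to the left of $t$, and at most $-\varepsilon b$ to the right of $t+A/b$. So $\operatorname{var}_\beta(\varphi_0)=O(b^{-2})$, contrary to Lemma 2.J. The case $U'(t-A/b)\le(1-2\varepsilon)b$ is excluded in the same way, with $\beta:=(1-\varepsilon)b$.

By (2.13), $U(t+r/b)-U(t)\to r$ for each $r$, and by convexity this difference is at least $r$. Dominated convergence gives $\bar F(t+s/b)\sim b^{-1}e^{-U(t)}e^{-s}$. Hence
$$N^d\bar F(b_N+a_Ns)\to e^{-s},$$
and by monotonicity the convergence is uniform on every half-line $[u,\infty]$. Theorem 2.E holds for all $\tau$, so the assertion follows by this change of the first coordinate. □

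## 3. Applications

The constants in Theorem 2.I are defined through the law of one height. We give two cases in which more can be said.

### 3.1. *The size of the fluctuations*

Let $\ell:=\lim_{s\to\infty}V(s)/s\in(0,\infty]$.

**Corollary 3.A.** *We have $a_N\to1/(2d\ell)$ and $b_N/\log N\to1/(2\ell)$. In particular, $\max_{\Lambda_N}\varphi-b_N$ tends to zero in probability if and only if $V$ grows faster than linearly.*

*Proof.* The first inequality in (2.10), with $u=t$, gives $\limsup W(t)/t\le2d\ell$. Lemma 2.H(c), applied to the $2d$ segments that start at the origin, gives $\liminf W(t)/t\ge(1-\varepsilon)^2\,2d\ell$ for every $\varepsilon$. So $W(t)/t\to2d\ell$, and the monotone function $U'$ has the same limit. Finally, $W(b_N)=d\log N$. □

For the solid-on-solid potential $V(s)=|s|$, for example, $b_N\sim\frac12\log N$, and $2d(\max_{\Lambda_N}\varphi-b_N)$ converges to a standard Gumbel variable.

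### 3.2. *Random Lipschitz functions*

**Corollary 3.B.** *For the hammock potential in any dimension $d\ge3$, the surface is localized, and* (1.2) *holds with*
$$c(\log N)^{1/d}\le b_N\le C(\log N)^{2/d},\qquad a_N=O\big((\log N)^{2/d-1}\big).$$

*Proof.* Only the bounds remain to be shown. The lower bound for $b_N$ follows from Lemma 2.H(b). If $\varphi_0>t$, the mean height over $\{|z|\le t/2\}$ exceeds $t/2$. This mean is centered and log-concave, with variance $O(t^{2-d})$ by (2.1). Hence $W(t)\ge ct^{d/2}-C$, which gives the upper bound.

The proof of Theorem 2.I shows that $U'(t)\sim W'(t)$, and $W'(t)\ge(W(t)-W(0))/t$ by convexity. So $a_N=O(b_N/\log N)$. □

## APPENDIX: QUOTED RESULTS

Let $\mu_n^\circ$ be the law of the surface on the graph $\Lambda_n$, and let $Z_n^\circ$ be its normalizing constant when one height is fixed. The *specific free energy* of a translation invariant law $\nu$ of height differences on $\mathbb Z^d$ is
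$$\lim_{n\to\infty}n^{-d}\big(H(\nu_n|\mu_n^\circ)-\log Z_n^\circ\big),$$
where $\nu_n$ is the marginal on $\Lambda_n$ and $H$ is relative entropy.

**Theorem A.A.** *Under Condition* 1, *the specific free energy has exactly one minimizer $\mu$. It is an ergodic gradient Gibbs measure of slope zero.*

*Proof.* See Sheffield (2005). Minimizers exist and are Gibbs measures, and their ergodic components are minimizers (Chapters 2 and 3). The surface tension is strictly convex on the interior of its domain, and for real heights the ergodic minimizer of each interior slope is unique (Section 8.6). Under Condition 1, zero is an interior slope and the surface tension is even, so zero is its only minimum. □

**Theorem A.B.** (a) *Marginals of log-concave functions are log-concave. Linear images and weak limits of log-concave laws are log-concave.*

(b) *If $X$ is a log-concave random vector in $\mathbb R^r$ with identity covariance matrix, and $g$ is 1-Lipschitz, then*
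$$\mathbb P[|g(X)-\operatorname{med}g(X)|>s]\le C\exp\big(-cs/\sqrt{\log2r}\,\big)$$
*with universal constants.*

*Proof.* For (a), see Prékopa (1973) and Borell (1974). Klartag (2023) bounds the Poincaré constant of $X$ by $C\log2r$, and (b) then follows from Gromov and Milman (1983). □

**Theorem A.C.** *If $\zeta\le\zeta'$ are admissible, then $\gamma_A^{\zeta'}$ stochastically dominates $\gamma_A^\zeta$. Increasing events are positively correlated under $\gamma_A^\zeta$, also after conditioning on an upper event of positive probability.*

*Proof.* By convexity of $V$, the total energy of $\varphi\vee\psi$ and $\varphi\wedge\psi$ is at most that of $\varphi$ and $\psi$. Upper events are closed under $\vee$ and $\wedge$. So the Holley and FKG inequalities apply, in the form given by Karlin and Rinott (1980). □

Finally, let $(I_i)$ be finitely many indicators with means $p_i$, attached to points $x_i$. For each $i$, divide the other indices into a strongly dependent set and a weakly dependent set. Let $Z_i$ be the sum of the indicators in the former, and let $\mathcal W_i$ be the $\sigma$-field generated by those in the latter.

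**Theorem A.D** (Local Stein theorem). *With $e_i:=\mathbb E|\mathbb E(I_i\mid\mathcal W_i)-p_i|$, the $d_2$-distance between the law of $\sum_iI_i\delta_{x_i}$ and that of the Poisson process with the same expectation measure is at most*
$$\sum_i\big(p_i^2+p_i\mathbb EZ_i+\mathbb E(I_iZ_i)\big)+\sum_ie_i.$$

*Proof.* See Barbour, Holst and Janson (1992), Theorem 10.F, or Schuhmacher (2005), Theorem A.D. □
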